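\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\argmin}{arg\,min}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\setlength{\parindent}{0in}
\parskip 7.2pt

\title{Explicit measurements for low-rank matrix recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nuclear-norm minimization recovers every $n\times n$ matrix of rank $r$ from $Cnr$ random linear measurements, and it does so stably. We show that nearly as few measurements suffice without any randomness. For all $n$ and $r$ we construct, in deterministic polynomial time, $m\leq nr\,L^{C\log\log L}$ rank-one measurements, where $L=\log(16n/r)$, from which nuclear-norm minimization recovers every matrix of rank at most $r$. For approximately low-rank matrices and noisy data, the error in the nuclear norm obeys the same bound as for Gaussian measurements, with absolute constants. We obtain the same guarantee from an explicit list of $nr\,2^{C(\log\log n)^3}$ Pauli matrices, which derandomizes quantum state tomography by compressed sensing. The proofs avoid the restricted isometry property. They rest on a short explicit list of orthogonal decompositions of $\C^n$ which, on average, divide every low-dimensional subspace evenly.
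\end{abstract}

\maketitle

\section{Introduction}

Compressed sensing asks for an $s$-sparse vector $x\in\mathbb{R}^n$ to be found from $m\ll n$ linear measurements $y=Ax$. For random $A$, about $s\log(n/s)$ measurements allow the linear program
\begin{equation}\tag{$L_1$}
\hat x=\argmin_z\|z\|_1\quad\text{such that}\quad Az=y
\end{equation}
to recover all such vectors~\cite{CT}. The usual proof goes through the restricted isometry property (RIP). Writing down matrices with this property is notoriously hard, and explicit constructions still lose a power of $s$ (see~\cite{KM} for recent progress).

Recovery does not require the RIP, however. Berinde, Gilbert, Indyk, Karloff and Strauss~\cite{BGIKS} showed that $(L_1)$ succeeds, and is stable in the $\ell_1$ norm, when $A$ is the adjacency matrix of a lossless expander graph. This gives explicit matrices with $s\,n^{o(1)}$ rows. For sparse vectors, then, randomness can be removed at a small cost.

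\subsection{Low-Rank Matrix Recovery}

Now let the unknown be an $n\times n$ matrix $M$ of rank about $r$. A measurement operator $\A$ acts by $(\A(M))_i=\langle A_i,M\rangle=\tr(A_i^*M)$ for $i=1,\dots,m$. Given $y$ with $\|\A(M)-y\|_2\leq\eta$, the standard estimate is
\begin{equation}\label{eqn:NNM}
\hat X=\argmin_X\|X\|_*\quad\text{such that}\quad\|\A(X)-y\|_2\leq\eta,
\end{equation}
where the nuclear norm $\|X\|_*$ is the sum of the singular values of $X$. Write $M_{[r]}$ for a best rank-$r$ approximation of $M$. If $m\geq Cnr$ and the $A_i$ have independent Gaussian entries of variance $1/m$, then with high probability
\begin{equation}\label{eqn:goal}
\|\hat X-M\|_*\leq C\|M-M_{[r]}\|_*+C\sqrt r\,\eta\qquad\text{for all }M;
\end{equation}
see~\cite{RFP,CP,KKRT}. The same holds for $Cnr\log^6n$ random Pauli measurements~\cite{Liu}, the ensemble used in quantum state tomography~\cite{GLFBE}.

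Eldar, Needell and Plan~\cite{ENP} asked how many measurements must be paid for a tractable method with worst-case guarantees. They proved that $4nr-4r^2$ Gaussian measurements determine every rank-$r$ matrix, and concluded that~\eqref{eqn:NNM} costs only a constant factor more. Both sides of their comparison are random. The algebraic side was soon made explicit: Forbes and Shpilka~\cite{FS} gave $4nr$ deterministic measurements and an efficient decoder for exactly low-rank, noiseless data, and they left stability as an open question. For positive semidefinite matrices, Kech~\cite{Kech} gave $O(nr)$ explicit measurements suited to a semidefinite program, without an estimate of the stability constant. Partial derandomizations such as~\cite{GKK} still sample the measurements at random. No explicit operator is known to have the low-rank RIP with $m$ near $nr$; see the discussion in~\cite[Section~6]{Foucart}.

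The expander argument does not carry over. A sparse vector has one of finitely many supports, whereas the column space of $M$ ranges over a continuum, and no basis is distinguished. We know of no earlier explicit operator with a nearly optimal number of measurements for which~\eqref{eqn:NNM} recovers all rank-$r$ matrices, even when $\eta=0$.

In this paper we construct such operators for every $n$ and $r$. They satisfy~\eqref{eqn:goal} with absolute constants, and the number of measurements exceeds $nr$ by a factor only slightly larger than a power of $\log(n/r)$.

\section{Recovery Results}\label{sec:results}

Logarithms are to base $2$, and $C$ denotes an absolute constant whose value may change. A list of matrices is \emph{explicit} if a deterministic algorithm computes it, to any requested number of bits, in time polynomial in $n$ and that number. We scale measurements so that $\|A_i\|_F\leq n/\sqrt m$, which matches the Gaussian scaling in~\eqref{eqn:goal}.

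\begin{theorem}[Explicit Recovery]\label{thm:main}
Let $1\leq r\leq n$ and $L=\log(16n/r)$. There is an explicit operator $\A:\C^{n\times n}\to\C^m$ with
$$
m\leq nr\,L^{C\log\log L},
$$
whose matrices $A_i$ have rank at most one and satisfy $\|A_i\|_F\leq n/\sqrt m$, with the following property. For every $M\in\C^{n\times n}$ and every $y$ with $\|\A(M)-y\|_2\leq\eta$, each solution of~\eqref{eqn:NNM} satisfies
\begin{equation}\label{eqn:error}
\|\hat X-M\|_*\leq4\|M-M_{[r]}\|_*+C\sqrt r\,\eta.
\end{equation}
In particular, every matrix of rank at most $r$ is recovered exactly when $\eta=0$.
\end{theorem}

\begin{remarks}
{\bfseries 1.} Every method needs $m\geq nr$, since the matrices supported on $r$ fixed rows form a subspace of that dimension. Our excess factor is $(n/r)^{o(1)}$ and depends only on the ratio $n/r$. Thus for each fixed $\gamma>0$, at most $\gamma n^2$ explicit measurements suffice for all ranks up to a constant multiple of $n$.

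{\bfseries 2.} The noise term is optimal for any operator with this scaling and any decoder. A uniformly random partial isometry $W$ of rank $r$ has $\E\|\A(W)\|_2^2\leq r$. For some $W$, therefore, both of $\pm\eta W/\sqrt r$ are consistent with $y=0$, and these are $2\sqrt r\,\eta$ apart.

{\bfseries 3.} For real matrices one may replace each $A_i$ by its real and imaginary parts. This doubles $m$ and does not change $\|\A(X)\|_2$ for real $X$.
\end{remarks}

The measurements can also be taken from the two classes used in tomography. Let $n=2^q$ and index the standard basis of $\C^n$ by $\F_2^q$. For $p=(p',p'')\in\F_2^q\times\F_2^q$, the \emph{Pauli matrix} $W_p$ is the signed permutation matrix given by $W_pe_z=(-1)^{p''\cdot z}e_{z+p'}$. Up to phases, these are the usual $q$-qubit Pauli observables.

\begin{theorem}[Pauli Measurements]\label{thm:pauli}
Let $n\geq4$ be a power of two and $1\leq r\leq n$. There is an explicit list $p_1,\dots,p_m$, possibly with repetitions, such that
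$$
m\leq nr\,2^{C(\log\log n)^3}
$$
and the guarantee~\eqref{eqn:error} holds for $A_i=\sqrt{n/m}\,W_{p_i}$.
\end{theorem}

\begin{theorem}[Orthonormal Bases]\label{thm:bases}
Let $n$ be a power of two, $1\leq r\leq n$ and $L=\log(16n/r)$. There is an explicit list of at most $r\,L^{C\log\log L}$ orthonormal bases of $\C^n$, with vectors $u_1,\dots,u_m$ in all, such that the guarantee~\eqref{eqn:error} holds for $A_i=(n/\sqrt m)\,u_iu_i^*$.
\end{theorem}

Section~\ref{sec:proofs} contains the proofs. Section~\ref{sec:discuss} compares the results with those for random measurements and says what remains open.

\section{General Results and Proofs}\label{sec:proofs}

All three theorems follow from a result on orthogonal decompositions. A \emph{$t$-splitting} of $\C^n$ is a list $\Pi=(\Pi_1,\dots,\Pi_t)$ of orthogonal projections of rank $n/t$ with sum $I$. We specify it by a unitary matrix $T$ such that $\Pi_x=T^*(e_xe_x^*\otimes I_{n/t})T$. We call $\Pi$ a \emph{stabilizer splitting} if $T$ is a Clifford unitary, meaning that conjugation by $T$ permutes the Pauli matrices up to phases. For a matrix $B$ with $n$ rows, put
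$$
\delta(\Pi,B)=\sum_{x=1}^t\Big\|B^*\Pi_xB-\frac1tB^*B\Big\|_*.
$$
This is small when most of the maps $\sqrt t\,\Pi_x$ nearly preserve the inner products between the columns of $B$. A list $\Pi^1,\dots,\Pi^D$ of $t$-splittings is \emph{$(R,\eps)$-balanced} if
$$
\E_j\,\delta(\Pi^j,B)\leq\eps\|B\|_F^2\qquad\text{for every $B$ with at most $R$ columns.}
$$
Here and below, $\E$ with a subscript is a uniform average over a finite set.

\begin{theorem}\label{thm:gen}
For every $\eps>0$ there is a constant $C_\eps$ with the following property. Let $R\leq n$ be powers of two and $L=\log(16n/R)$. There is an explicit $(R,\eps)$-balanced list of $D\leq L^{C\log\log L}$ splittings of $\C^n$ into subspaces of a common dimension $b\leq C_\eps R$. For $n\geq4$ the same is true of a list of $D\leq2^{C(\log\log n)^3}$ stabilizer splittings.
\end{theorem}

\begin{remarks}
{\bfseries 1.} For $R=1$, balanced lists are the metric uncertainty relations of Fawzi, Hayden and Sen~\cite{FHS}, whose explicit construction adapts Indyk's embedding of $\ell_2$ into $\ell_1$~\cite{Indyk}. For general $R$ they are quantum-to-classical extractors in the sense of~\cite{BFW}, for pure states with $R$-dimensional side information. Spectral constructions of such objects need long seeds, that is, large $D$~\cite{BFSS}. A link between quantum extractors and rank minimization is suggested in~\cite{Fawzi}.

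{\bfseries 2.} The proof uses several ideas from the theory of extractors. Lemma~\ref{lem:pauli} is a form of Trevisan's extractor~\cite{Trevisan} with the weak designs of~\cite{RRV}. That extractor is known to tolerate quantum side information~\cite{DPVR} (see~\cite{CW} for recent work in this direction). We give a direct proof of the form we need, using small-bias Pauli matrices as in~\cite{AS}. Lemmas~\ref{lem:factor} and~\ref{lem:control} are matrix counterparts of steps in the zig-zag product~\cite{RVW,CRVW} and in block-source extraction~\cite{NZ}. Repeated extraction goes back to~\cite{WZ}.
\end{remarks}

The plan is as follows. We first locate a tensor factor of $\C^n$ on which $B$ can be split evenly by Pauli matrices. This takes a rather long list of splittings, but the choice from that list can be made by a second, much coarser splitting of the complementary factor. The resulting short list reduces $\log(n/R)$ by a constant fraction, and we iterate.

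We use some standard facts (see~\cite{Bhatia}). Deleting the off-diagonal blocks of a matrix does not increase its nuclear norm. If $P,Q\succeq0$ have Frobenius norm at most $1$, then H\"older's inequality for the Schatten norms with exponents $4,2,4$, applied to $P^{1/2}(P^{1/2}Q^{1/2})Q^{1/2}$, gives
\begin{equation}\label{eqn:holder}
\|PQ\|_*\leq\langle P,Q\rangle^{1/2}.
\end{equation}
By Cauchy--Schwarz, $\sum_x\|B^*\Pi_xB'\|_*\leq\|B\|_F\|B'\|_F$. Hence $\delta(\Pi,B)\leq2\|B\|_F^2$, and
\begin{equation}\label{eqn:lip}
|\delta(\Pi,B)-\delta(\Pi,B')|\leq4\|B-B'\|_F\qquad\text{if }\|B\|_F,\|B'\|_F\leq1.
\end{equation}
Pauli matrices satisfy $W_pW_{\tilde p}=\pm W_{p+\tilde p}$ and $W_pW_{\tilde p}W_p^*=(-1)^{[p,\tilde p]}W_{\tilde p}$, where $[\cdot,\cdot]$ is the standard symplectic form on $\F_2^{2q}$. They form an orthogonal basis of the $2^q\times2^q$ matrices. If $\ell$ commuting Pauli matrices have linearly independent labels, their joint eigenspaces form a stabilizer $2^\ell$-splitting, whose Clifford unitary is found by linear algebra over $\F_2$~\cite{Gottesman}.

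\subsection{Splitting one tensor factor}

Write $\C^n=\C^d\otimes\C^{n'}$ with $d=2^q$, and let $\N$ be the algebra of matrices of the form $I_d\otimes H$. Define
$$
\mu(B)=\max\{\|NB\|_*:N\in\N,\ \|N\|_F\leq1\}.
$$
The first lemma says that $B$ can be split evenly by acting on $\C^d$ alone, provided that $\mu(B)$ is small.

\begin{lemma}\label{lem:pauli}
Let $q\geq2$, $1\leq\ell\leq q$ and $v\geq1$ be integers, and put $\tau=2\lceil6\log q\rceil$. There are stabilizer $2^\ell$-splittings $P^\omega$ of $\C^d$, indexed by $\omega\in\{0,1\}^{\tau v}$ and each computable in time polynomial in $d$ and $v$, such that for all $n'$ and all $B$ with $\|B\|_F\leq1$,
$$
\E_\omega\,\delta(P^\omega\otimes I,B)\leq4\ell\Big(q^{-2}+2^{\ell e^{\tau/v}}\mu(B)\Big).
$$
\end{lemma}

\begin{proof}
We write $W_p$ also for $W_p\otimes I_{n'}$.

\emph{Step 1: the labels.} Identify $z\in\{0,1\}^\tau$ with a pair $(\alpha,\beta)$ of elements of $\F_{2^{\tau/2}}$. Following~\cite{AGHP}, let $\phi(z)=(\mathrm{Tr}(\alpha^i\beta))_{0\leq i<2q}\in\F_2^{2q}$, where $\mathrm{Tr}$ is the trace to $\F_2$. A nonzero linear functional of $\phi(z)$ equals $\mathrm{Tr}(f(\alpha)\beta)$ for a nonzero polynomial $f$ of degree less than $2q$. It is unbiased in $\beta$ unless $f(\alpha)=0$. Hence
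\begin{equation}\label{eqn:bias}
\big|\E_z(-1)^{[p,\phi(z)]}\big|\leq2q\,2^{-\tau/2}\leq q^{-4}\qquad(p\neq0).
\end{equation}
Next choose functions $f_1,\dots,f_{2\ell}:\{1,\dots,\tau\}\to\{1,\dots,v\}$ such that, if $f_i$ and $f_j$ agree at $a_{ij}$ points, then
\begin{equation}\label{eqn:design}
\sum_{j<i}2^{a_{ij}}\leq2\ell e^{\tau/v}\qquad\text{for every }i.
\end{equation}
For a uniformly random $f_i$ each summand has mean $(1+1/v)^\tau\leq e^{\tau/v}$. So $f_i$ can be found by fixing its values one at a time, never increasing the conditional mean of the sum. View $\omega$ as a $\tau\times v$ array of bits and set
$$
p_i=\phi\big(\omega_{1,f_i(1)},\dots,\omega_{\tau,f_i(\tau)}\big),\qquad i=1,\dots,2\ell.
$$

\emph{Step 2: the translates of $B$ are nearly orthogonal.} Let $S_0=B$ and $S_i=2^{-1/2}[\,S_{i-1},\ W_{p_i}S_{i-1}\,]$. Put $Y_i=S_{i-1}^*W_{p_i}S_{i-1}$. The matrix $S_i^*S_i-\frac12I_2\otimes S_{i-1}^*S_{i-1}$ has zero diagonal blocks and off-diagonal blocks $Y_i/2$ and $Y_i^*/2$, so its nuclear norm is $\|Y_i\|_*$. By the triangle inequality,
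\begin{equation}\label{eqn:hybrid}
\gamma(\omega):=\big\|S_{2\ell}^*S_{2\ell}-4^{-\ell}I\otimes B^*B\big\|_*\leq\sum_{i=1}^{2\ell}\|Y_i\|_*.
\end{equation}
Fix $i$, and fix all bits of $\omega$ except the $\tau$ bits $z$ which define $p_i=\phi(z)$. As $z$ varies, each $p_j$ with $j<i$ takes at most $2^{a_{ij}}$ values. By~\eqref{eqn:design}, all these values lie in one subspace $K\subset\F_2^{2q}$ of dimension at most $2\ell e^{\tau/v}$. Let
$$
\xi=\big(\E_{p\in K}W_pBB^*W_p^*\big)^{1/2}.
$$
This matrix does not depend on $z$, and $\|\xi\|_F\leq1$.

For every $z$, the matrix $S=|K|^{-1/2}[W_pS_{i-1}]_{p\in K}$ satisfies $SS^*=\xi^2$, because $p_1,\dots,p_{i-1}\in K$. The diagonal blocks of $S^*W_{p_i}S$ are $\pm Y_i/|K|$. Using the polar decomposition of $S$ and then~\eqref{eqn:holder}, we get
$$
\|Y_i\|_*\leq\|S^*W_{p_i}S\|_*=\|\xi W_{p_i}\xi\|_*\leq\langle\xi,W_{p_i}\xi W_{p_i}^*\rangle^{1/2}.
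$$
Expand $\xi$ in the Pauli basis of the first factor, and let $N\in\N$ be the term with label $0$. By~\eqref{eqn:bias},
$$
\E_z\langle\xi,W_{p_i}\xi W_{p_i}^*\rangle\leq q^{-4}+\|N\|_F^2.
$$
The matrix $N$ is Hermitian and commutes with every $W_p$. Therefore
$$
\|N\|_F^2=\tr(N\xi)\leq\|N\xi\|_*=|K|^{-1/2}\big\|[W_pNB]_{p\in K}\big\|_*\leq|K|^{1/2}\mu(B)\|N\|_F.
$$
So $\|N\|_F\leq2^{\ell e^{\tau/v}}\mu(B)$. Jensen's inequality and~\eqref{eqn:hybrid} now give
\begin{equation}\label{eqn:gamma}
\E_\omega\gamma(\omega)\leq2\ell\Big(q^{-2}+2^{\ell e^{\tau/v}}\mu(B)\Big).
\end{equation}

\emph{Step 3: passing to a splitting.} Fix $\omega$ and define $\Lambda:\F_2^{2\ell}\to\F_2^{2q}$ by $\Lambda g=\sum_ig_ip_i$. The blocks of $S_{2\ell}$ are $\pm2^{-\ell}W_{\Lambda g}B$. The alternating form $[\Lambda g,\Lambda g']$ vanishes on some $\ell$-dimensional subspace $G$. The matrices $W_{\Lambda g}$ with $g\in G$ commute, so after multiplication by phases they form a unitary representation $\pi$ of $G$. (Make them Hermitian on a basis of $G$ and extend by products.)

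In the matrix defining $\gamma(\omega)$, keep only the diagonal blocks belonging to the $2^\ell$ cosets of $G$. These blocks are conjugate to one another by diagonal matrices of signs. Thus
$$
\gamma(\omega)\geq2^{-\ell}\big\|[B^*\pi(g)^*\pi(g')B]_{g,g'\in G}-I\otimes B^*B\big\|_*.
$$
For each character $x$ of $G$ let $P_x\otimes I=\E_{g\in G}\,x(g)\pi(g)$. These are orthogonal projections with sum $I$. Conjugating by the Fourier matrix of $G$ turns the last inequality into
\begin{equation}\label{eqn:fourier}
\gamma(\omega)\geq\sum_x\big\|B^*(P_x\otimes I)B-2^{-\ell}B^*B\big\|_*.
\end{equation}
If $\Lambda$ is injective on $G$, then $(P_x)$ is a stabilizer splitting, and we take it as $P^\omega$. Otherwise $\pi(g)=\pm I$ for some $g\neq0$, so at least half of the $P_x$ vanish. Taking traces in~\eqref{eqn:fourier} then gives $\gamma(\omega)\geq\|B\|_F^2$, and we let $P^\omega$ be the splitting with $T=I$. In both cases $\delta(P^\omega\otimes I,B)\leq2\gamma(\omega)$, and~\eqref{eqn:gamma} completes the proof.
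\end{proof}

\subsection{Finding a good factor}

To make $\mu$ small we use quantum expanders. Gross and Eisert~\cite{GE} give, in every odd dimension, eight explicit unitary matrices $V$ such that $\|\E_VV^*XV\|_F\leq\lambda\|X\|_F$ for all $X$ of trace zero, where $\lambda=5\sqrt2/8<1$. We need even dimensions.

\begin{lemma}\label{lem:expander}
There is an absolute positive integer $c_0$ such that, for every even $k\geq4$, there is an explicit list of $2^{c_0}$ unitary $k\times k$ matrices with $\|\E_VV^*XV\|_F\leq\frac12\|X\|_F$ whenever $\tr X=0$.
\end{lemma}

\begin{proof}
Take the eight matrices $V$ in dimension $k-1$. Let $\Psi_1$ be the average of the conjugations by $V\oplus(\pm1)$, and $\Psi_2$ the average of those by $(\pm1)\oplus V$. On matrices of trace zero and for $h\geq1$, the power $\Psi_1^h$ is within $\lambda^h$ in operator norm of the orthogonal projection onto the line through $e_ke_k^*-I/k$. The same holds for $\Psi_2^h$ and $e_1e_1^*-I/k$. The angle between these lines has cosine $1/(k-1)\leq1/3$. So $\Psi_2^h\Psi_1^h$ has norm at most $1/3+2\lambda^h$ on matrices of trace zero, which is below $1/2$ for $h=21$. It is an average of $16^{2h}$ unitary conjugations.
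\end{proof}

\begin{lemma}\label{lem:factor}
Let $s$ and $c\leq2^{s/4}$ be positive integers. Put $q=2c_0s$ and $d=2^q$, and let $n\geq d^3$ be a power of two. There are explicit unitary $n\times n$ matrices $F_1,\dots,F_c$ with the following property. If $B$ has at most $n/d^3$ columns and $\|B\|_F=1$, then there are matrices $B_1,\dots,B_c$ with
$$
\|B_a\|_F\leq1,\qquad\mu(B_a)\leq2^{-s/4},\qquad\E_a\|F_aB-B_a\|_F^2\leq2/c.
$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:expander} in dimension $n'=n/d$ and form all products of length $s$. This gives unitary matrices $V_\alpha$, which we index by the field $\F$ with $2^{c_0s}$ elements. The map $\Psi(H)=\E_\alpha V_\alpha^*HV_\alpha$ fixes $I$, preserves the trace, and has norm at most $2^{-s}$ on matrices of trace zero. Index the basis of $\C^d$ by $\F^2$, identify $1,\dots,c$ with distinct elements of $\F$, and let
$$
F_a=\sum_{\alpha,\beta\in\F}e_{\alpha\beta}e_{\alpha\beta}^*\otimes V_{\alpha+a\beta}.
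$$
If $a\neq a'$, then $(\alpha+a\beta,\alpha+a'\beta)$ runs over $\F^2$. So for positive semidefinite $N=I\otimes H$ and $N'=I\otimes H'$,
\begin{equation}\label{eqn:pair}
\langle F_a^*NF_a,F_{a'}^*N'F_{a'}\rangle=d\,\langle\Psi(H),\Psi(H')\rangle\leq\frac{\tr N\,\tr N'}n+4^{-s}\|N\|_F\|N'\|_F.
\end{equation}

Suppose $B$ has $k$ columns. The $d$ row blocks of $F_aB$ have $dk$ columns in all. Hence there is an orthogonal projection $Q_a\in\N$ of rank at most $d^2k$ with $Q_aF_aB=F_aB$. Let $\mathcal C_a$ be the convex hull of the matrices $F_a^*NZ$, where $Z\in\C^{n\times k}$ has operator norm at most $1$ and
\begin{equation}\label{eqn:tests}
N\in\N,\qquad N=Q_aNQ_a\succeq0,\qquad\|N\|_F\leq1.
\end{equation}
This set is compact and contains $0$. Each such $N$ has $(\tr N)^2\leq d^2k\leq4^{-s}n$. For $a\neq a'$, inequalities~\eqref{eqn:holder} and~\eqref{eqn:pair} therefore give
\begin{equation}\label{eqn:orth}
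|\langle F_a^*NZ,F_{a'}^*N'Z'\rangle|\leq\|(F_a^*NF_a)(F_{a'}^*N'F_{a'})\|_*\leq2^{1-s}.
\end{equation}
By convexity, the same bound holds for the inner product of any point of $\mathcal C_a$ with any point of $\mathcal C_{a'}$.

Let $G_a$ be the point of $2^{s/4}\mathcal C_a$ nearest to $B$, and set $B_a=F_a(B-G_a)$. Then $\|B_a\|_F\leq1$, and
\begin{equation}\label{eqn:nearest}
\re\langle G,B-G_a\rangle\leq\re\langle G_a,B-G_a\rangle\leq\|G_a\|_F-\|G_a\|_F^2\leq1
\end{equation}
for all $G\in2^{s/4}\mathcal C_a$. Since $Q_aB_a=B_a$, the maximum defining $\mu(B_a)$ is attained at a matrix satisfying~\eqref{eqn:tests}: replace $N$ by $(Q_aN^*NQ_a)^{1/2}$. So the maximum over $G$ of the left side of~\eqref{eqn:nearest} is $2^{s/4}\mu(B_a)$, and $\mu(B_a)\leq2^{-s/4}$.

Taking $G=0$ in~\eqref{eqn:nearest} gives $\|G_a\|_F^2\leq\re\langle G_a,B\rangle$. Put $\theta=\sum_a\|G_a\|_F^2$. Summing over $a$ and using~\eqref{eqn:orth}, we obtain
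$$
\theta^2\leq\Big\|\sum_aG_a\Big\|_F^2\leq\theta+c^2\,2^{s/2}\,2^{1-s}\leq\theta+2.
$$
Thus $\theta\leq2$. Since $\|F_aB-B_a\|_F=\|G_a\|_F$, the lemma follows.
\end{proof}

We record what Lemmas~\ref{lem:pauli} and~\ref{lem:factor} give together. In the setting of Lemma~\ref{lem:factor}, suppose that $s$ exceeds a suitable absolute constant and that
\begin{equation}\label{eqn:cond}
\ell e^{\tau/v}\leq s/8.
\end{equation}
Apply Lemma~\ref{lem:pauli} to each $B_a$ and use~\eqref{eqn:lip}. For every $B$ with at most $n/d^3$ columns and $\|B\|_F=1$, this yields
\begin{equation}\label{eqn:both}
\E_a\E_\omega\,\delta(P^\omega\otimes I,F_aB)\leq4\ell\big(q^{-2}+2^{-s/8}\big)+4\sqrt{2/c}\leq\frac1s+\frac6{\sqrt c}.
\end{equation}
Our first use of~\eqref{eqn:both} produces coarse splittings from a short list.

\begin{lemma}\label{lem:coarse}
There is an absolute constant $C_1$ with the following property. If $w\geq C_1$ is an integer and $R\leq n$ are powers of two with $\log(n/R)\geq C_1w^2$, then there is an explicit $(R,7/w)$-balanced list of at most $w^{C}$ $2^w$-splittings of $\C^n$.
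\end{lemma}

\begin{proof}
Take $s=64w^2$, $\ell=w$, $v=40$ and $c=w^2$. For large $w$ we have $c\leq2^{s/4}$ and $\tau\leq13\log s$. Then $e^{\tau/v}\leq\sqrt s=8w$, which is~\eqref{eqn:cond}. Also $R\leq n/d^3$ if $C_1\geq384c_0$. By~\eqref{eqn:both}, the splittings $F_a^*(P^\omega\otimes I)F_a$ are $(R,7/w)$-balanced. Their number is $w^22^{40\tau}\leq w^C$.
\end{proof}

\subsection{Shortening the list}

The next lemma replaces an average over $\omega$ by a single splitting. If $B$ has row blocks $B^{(1)},\dots,B^{(d)}$ with respect to $\C^n=\C^d\otimes\C^{n'}$, write $\widetilde B=[B^{(1)},\dots,B^{(d)}]$. This matrix has $n'$ rows, $d$ times as many columns as $B$, and the same Frobenius norm.

\begin{lemma}\label{lem:control}
Let $P^\omega$, $\omega\in\Omega$, be $t$-splittings of $\C^d$, and let $\Gamma=(\Gamma_\omega)_{\omega\in\Omega}$ be one $|\Omega|$-splitting of $\C^{n'}$. Then $\Pi_x=\sum_\omega P^\omega_x\otimes\Gamma_\omega$ defines a $t$-splitting of $\C^n$, and
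$$
\delta(\Pi,B)\leq\delta(\Gamma,\widetilde B)+\E_\omega\,\delta(P^\omega\otimes I,B).
$$
\end{lemma}

\begin{proof}
If $P^\omega$ is specified by $T^\omega$, then $\Pi$ is specified by the unitary matrix $\sum_\omega T^\omega\otimes\Gamma_\omega$.

For a $d\times d$ matrix $P\succeq0$ and a $d\times d$ array $G$ of square blocks, let $\Theta_P(G)=\sum_{i,j}P_{ij}G_{ij}$. The map $\Theta_P$ preserves positive semidefiniteness, and $\sum_x\tr\Theta_{P^\omega_x}(G)=\tr G$. Separating a Hermitian $G$ into its positive and negative parts, we get $\sum_x\|\Theta_{P_x^\omega}(G)\|_*\leq\|G\|_*$.

Now $B^*(P\otimes H)B=\Theta_P(\widetilde B^*H\widetilde B)$. With $G^\omega=\widetilde B^*(\Gamma_\omega-I/|\Omega|)\widetilde B$, it follows that
$$
B^*\Pi_xB-\frac1tB^*B=\sum_\omega\Theta_{P_x^\omega}(G^\omega)+\E_\omega\Big(B^*(P_x^\omega\otimes I)B-\frac1tB^*B\Big).
$$
Take nuclear norms, sum over $x$, and note that $\sum_\omega\|G^\omega\|_*=\delta(\Gamma,\widetilde B)$.
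\end{proof}

\begin{lemma}\label{lem:stage}
There are absolute constants $\kappa>0$ and $\Delta_0$ with the following property. Let $R\leq n$ be powers of two with $\Delta=\log(n/R)\geq\Delta_0$. For some integer $\ell\in[\kappa\Delta,\Delta/2]$ there is an explicit $(R,(\log\Delta)^{-2})$-balanced list of at most $(\log\Delta)^C$ $2^\ell$-splittings of $\C^n$. The same holds for a list of at most $2^{C(\log\log n)^2}$ stabilizer splittings.
\end{lemma}

\begin{proof}
Throughout, $\Delta$ is large. Take $s=\lfloor\Delta/(8c_0)\rfloor$, so that $q=2c_0s\leq\Delta/4$, and set
$$
\ell=\lfloor s/24\rfloor,\qquad v=\tau,\qquad w=\tau^2,\qquad c=w^2.
$$
Then~\eqref{eqn:cond} holds, $c\leq2^{s/4}$, and $R\leq n/d^3$. Also $w$ lies between $100\log^2\Delta$ and $200\log^2\Delta$. Lemma~\ref{lem:pauli} provides $2^w$ splittings $P^\omega$ of $\C^d$.

With $n'=n/d$ we have $\log(n'/(dR))=\Delta-2q\geq\Delta/2\geq C_1w^2$. So Lemma~\ref{lem:coarse} provides a $(dR,7/w)$-balanced list of at most $w^C$ $2^w$-splittings $\Gamma^j$ of $\C^{n'}$. Define
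$$
\Pi_x^{a,j}=F_a^*\Big(\sum_\omega P_x^\omega\otimes\Gamma^j_\omega\Big)F_a.
$$
There are at most $cw^C\leq(\log\Delta)^{C}$ pairs $(a,j)$. Suppose $B$ has at most $R$ columns and $\|B\|_F=1$. Then $\widetilde{F_aB}$ has at most $dR$ columns and does not depend on $j$. By Lemma~\ref{lem:control} and~\eqref{eqn:both},
$$
\E_a\E_j\,\delta(\Pi^{a,j},B)\leq\frac7w+\frac1s+\frac6w\leq\frac1{\log^2\Delta}.
$$

For stabilizer splittings, use Lemma~\ref{lem:pauli} directly with $d=n$, $n'=1$, $v=\tau$ and $\ell=\lfloor\Delta/12\rfloor$. Now $\N$ consists of the multiples of $I$, so $\mu(B)=\|B\|_*/\sqrt n\leq2^{-\Delta/2}$. Since $q=\log n\geq\Delta$, the error is at most $\frac\Delta3(\Delta^{-2}+2^{-\Delta/4})\leq(\log\Delta)^{-2}$. The list has $2^{\tau^2}\leq2^{C(\log\log n)^2}$ members.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Balanced lists can be composed. Let the unitary matrices $T_j$ specify an $(R,\eps_1)$-balanced list of $t$-splittings $\Pi^j$ of $\C^n$. Let $(\Gamma^i)$ be an $(R,\eps_2)$-balanced list of $t'$-splittings of $\C^{n/t}$. The projections $T_j^*(e_xe_x^*\otimes\Gamma^i_{x'})T_j$ form a $tt'$-splitting $\Pi^{j,i}$, which is a stabilizer splitting if $\Pi^j$ and $\Gamma^i$ are. If $B_{j,x}$ is the $x$th row block of $T_jB$, the triangle inequality gives
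$$
\delta(\Pi^{j,i},B)\leq\delta(\Pi^j,B)+\sum_x\delta(\Gamma^i,B_{j,x}).
$$
Each $B_{j,x}$ has as many columns as $B$, and $\sum_x\|B_{j,x}\|_F^2=\|B\|_F^2$. So the list $(\Pi^{j,i})$ is $(R,\eps_1+\eps_2)$-balanced.

Fix a constant $\Delta_*\geq\Delta_0$. Start from the trivial splitting, with $t=1$ and error zero. As long as the current subspaces have a dimension $b$ with $\Delta=\log(b/R)\geq\Delta_*$, compose with the list which Lemma~\ref{lem:stage} gives for $\C^b$. Each step multiplies $\Delta$ by a factor between $1/2$ and $1-\kappa$. We stop after at most $C\log L$ steps, with $b\leq2^{\Delta_*}R$. Counting the steps from the last to the first, the total error is at most
$$
\sum_{h\geq0}\Big(\log\Delta_*+h\log\frac1{1-\kappa}\Big)^{-2}.
$$
This is at most $\eps$ when $\Delta_*$ is large enough in terms of $\eps$.

The length of the final list is at most $(\log L)^{C\log L}=L^{C\log\log L}$. For stabilizer splittings it is at most $2^{C(\log\log n)^2\log L}\leq2^{C(\log\log n)^3}$. All lists used have length polynomial in $n$. All choices are made by finite-field or integer computations, and every unitary matrix is obtained by sums and products from Clifford unitaries and those of Lemma~\ref{lem:expander}. The construction is therefore explicit.
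\end{proof}

\subsection{From splittings to recovery}

We will measure the diagonal blocks of the unknown matrix in each splitting. For a list $(\Pi^j)$, put
$$
\Phi_j(X)=\sum_x\Pi_x^jX\Pi_x^j.
$$
The next lemma is a robust null space property. It plays the part which graph expansion plays in~\cite{BGIKS}.

\begin{lemma}\label{lem:nsp}
Let $r\leq n/2$ divide $n$, and let $(\Pi^j)$ be $(2r,\eps)$-balanced. Then every $X\in\C^{n\times n}$ satisfies
$$
\|X_{[r]}\|_*\leq4\sqrt\eps\,\|X\|_*+\E_j\|\Phi_j(X)\|_*.
$$
\end{lemma}

\begin{proof}
We suppress the index $j$. The Powers--St{\o}rmer inequality~\cite{PS} states that $\|P^{1/2}-Q^{1/2}\|_F^2\leq\|P-Q\|_*$ for $P,Q\succeq0$. Together with the polar decomposition of $\Pi_xB$, it shows that every $B$ with at most $n$ columns satisfies
\begin{equation}\label{eqn:polar}
\Pi_xB=t^{-1/2}J_x(B^*B)^{1/2}+E_x,\qquad J_x^*J_x=I,\qquad\sum_x\|E_x\|_F^2\leq\delta(\Pi,B).
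\end{equation}
Group the singular values of $X$, in decreasing order, into blocks of $r$. This gives $X=X_0+X_1+\cdots$, where $X_l=U_l\Sigma_lV_l^*$ and $X_0=X_{[r]}$.

\emph{The leading block keeps its norm.} Apply~\eqref{eqn:polar} to $B=U_0\Sigma_0^{1/2}$ and, with primes, to $B'=V_0\Sigma_0^{1/2}$. Both have squared Frobenius norm $\|X_0\|_*$, and
$$
\Pi_xX_0\Pi_x=t^{-1}J_x\Sigma_0(J_x')^*+E_x(\Pi_xB')^*+t^{-1/2}J_x\Sigma_0^{1/2}(E_x')^*.
$$
Sum the nuclear norms over $x$ and use Cauchy--Schwarz on the last two terms. We get
$$
\|\Phi(X_0)\|_*\geq\|X_0\|_*-\|X_0\|_*^{1/2}\big(\delta(\Pi,B)^{1/2}+\delta(\Pi,B')^{1/2}\big).
$$
Averaging over $j$ gives
\begin{equation}\label{eqn:head}
\E_j\|\Phi_j(X_0)\|_*\geq(1-2\sqrt\eps)\|X_0\|_*.
\end{equation}

\emph{The other blocks cannot cancel it.} Let $Q_x$ be the orthogonal projection onto the column space of $\Pi_xU_0$, and let $Q=\sum_xQ_x$. Fix $l\geq1$ and apply~\eqref{eqn:polar} to $B=[U_0,U_l]$, for which $B^*B=I_{2r}$. Write $J_x=[J_x^0,J_x^1]$ and $E_x=[E_x^0,E_x^1]$ accordingly. Since $Q_x$ has rank at most $r$ and $(I-Q_x)\Pi_xU_0=0$,
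$$
\|Q_xJ_x^1\|_F^2\leq r-\|Q_xJ_x^0\|_F^2=\|(I-Q_x)J_x^0\|_F^2\leq t\|E_x^0\|_F^2.
$$
Hence $\|Q_xU_l\|_F=\|Q_x\Pi_xU_l\|_F\leq\|E_x^0\|_F+\|E_x^1\|_F\leq\sqrt2\|E_x\|_F$. Squaring, summing over $x$ and averaging gives $\E_j\|QU_l\|_F^2\leq4\eps r$. The ordering of the singular values implies $\sqrt r\|X_l\|_F\leq\|X_{l-1}\|_*$. Therefore
\begin{equation}\label{eqn:tail}
\E_j\|QX_l\|_*\leq\E_j\|QU_l\|_F\,\|X_l\|_F\leq2\sqrt\eps\,\|X_{l-1}\|_*.
\end{equation}
The projection $Q$ commutes with each $\Pi_x$, and $Q\Phi(X_0)=\Phi(X_0)$. So
$$
\|\Phi(X)\|_*\geq\|Q\Phi(X)\|_*\geq\|\Phi(X_0)\|_*-\sum_{l\geq1}\|QX_l\|_*.
$$
Average over $j$ and insert~\eqref{eqn:head} and~\eqref{eqn:tail}.
\end{proof}

It remains to deduce the three theorems of Section~\ref{sec:results}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Round $n$ and $r$ up to powers of two $n_1$ and $r_1$, and pad $n\times n$ matrices with zeros. Apply Theorem~\ref{thm:gen} in $\C^{n_1}$ with $R=2r_1$ and $\eps=2^{-10}$. This gives $D\leq L^{C\log\log L}$ splittings, specified by unitary matrices $T_j$, into subspaces of dimension $b\leq Cr$. (If $r_1=n_1$, use the trivial splitting, for which the conclusion of Lemma~\ref{lem:nsp} is obvious.)

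The map $\Phi_j$ is an orthogonal projection. Its range has an orthonormal basis consisting of the $n_1b$ rank-one matrices $T_j^*(e_xe_x^*\otimes e_\alpha e_\beta^*)T_j$. Let $m=Dn_1b$, and let the $A_i$ be the upper left $n\times n$ corners of these matrices, multiplied by $n/\sqrt m$. Then
\begin{equation}\label{eqn:energy}
\|\A(X)\|_2^2=\frac{n^2}{n_1b}\,\E_j\|\Phi_j(X)\|_F^2.
\end{equation}
Since $\|\Phi_j(X)\|_*\leq\sqrt{n_1}\|\Phi_j(X)\|_F$ and $n_1\leq2n$, Lemma~\ref{lem:nsp} yields
\begin{equation}\label{eqn:nsp}
\|X_{[r]}\|_*\leq\tfrac14\|X\|_*+2\sqrt b\,\|\A(X)\|_2\qquad\text{for all }X.
\end{equation}
In fact it yields $\frac18$ in place of $\frac14$. So~\eqref{eqn:nsp} survives a change in each $A_i$ of operator norm at most $1/(16\sqrt{bm})$, and $O(\log n)$ bits per entry are enough.

The last step is standard~\cite{KKRT}. Let $H=\hat X-M$, so that $\|\A(H)\|_2\leq2\eta$. Since $M$ is feasible, Mirsky's inequality for singular values gives
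\begin{align*}
\|M\|_*\geq\|M+H\|_*&\geq\sum_i|\sigma_i(M)-\sigma_i(H)|\\
&\geq\|M\|_*-2\|M-M_{[r]}\|_*+\|H\|_*-2\|H_{[r]}\|_*.
\end{align*}
Combining this with~\eqref{eqn:nsp} for $X=H$, we obtain $\|H\|_*\leq4\|M-M_{[r]}\|_*+16\sqrt b\,\eta$. This proves~\eqref{eqn:error}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pauli}]
Repeat the last proof with the stabilizer splittings of Theorem~\ref{thm:gen}; here $n_1=n$. The block-diagonal matrices with blocks of size $b$ are spanned by $nb$ Pauli matrices. Since $T_j$ is a Clifford unitary, so is the range of $\Phi_j$. List these Pauli matrices for every $j$, so that $m=Dnb$. After division by $\sqrt n$, those for a given $j$ form an orthonormal basis of the range of $\Phi_j$. Hence~\eqref{eqn:energy} holds, and the rest of the proof is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bases}]
Use the splittings from the proof of Theorem~\ref{thm:main}. Since $b$ is a power of two, $\C^b$ has $b+1$ explicit mutually unbiased bases~\cite{WF}. Their vectors $u$ satisfy $\sum_u|u^*Yu|^2=\|Y\|_F^2+|\tr Y|^2$ for every $Y$. The vectors $T_j^*(e_x\otimes u)$ form $D(b+1)$ orthonormal bases of $\C^n$, and the resulting operator has $\|\A(X)\|_2^2\geq\frac n{b+1}\E_j\|\Phi_j(X)\|_F^2$. This again implies~\eqref{eqn:nsp}, and hence~\eqref{eqn:error}.
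\end{proof}

\section{Discussion}\label{sec:discuss}

The comparison in~\cite{ENP} shows that, for random measurements, tractability costs a constant factor. Theorem~\ref{thm:main} shows that tractability, stability and explicitness together cost at most $L^{C\log\log L}$, with the usual convex program as the decoder. Theorem~\ref{thm:pauli} has a counterpart for vectors in the deterministic sparse Walsh--Hadamard transform of Cheraghchi and Indyk~\cite{CI}, which also samples on a union of linear subspaces.

Our operators fall short of Gaussian ones in three ways. First, the excess factor is unbounded. It arises because the proof of Theorem~\ref{thm:gen} has about $\log L$ steps, each of which multiplies the length of the list by a power of $\log L$. We do not know whether $Cnr$ explicit measurements suffice. By Lemma~\ref{lem:nsp}, it would be enough to prove Theorem~\ref{thm:gen} with $D$ bounded.

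Second, we do not obtain the RIP, nor the sharper error bound in the Frobenius norm which it implies. Block-diagonal measurements cannot have the RIP when $m\ll n^2$: by~\eqref{eqn:energy} with $n_1=n$, a rank-one matrix of unit norm inside a single block has $\|\A(X)\|_2^2\geq n^2/m$. An explicit low-rank RIP with $m$ near $nr$ remains open.

Third, our constants are very large and we have not tried to reduce them. The results are asymptotic, and finding explicit measurements that perform as well at practical sizes is a separate problem.

\end{document}
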